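\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
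\newcommand{\del}{\partial}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\Zb}{\overline{Z}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title{Semiampleness and canonical compactifications\\ for irregular flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a flat algebraic connection on a smooth complex quasi-projective variety,
with semisimple differential Galois group $G$. We prove that on any compactification
without turning points, the locus where the connection is irregular is the support of a
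canonical semiample divisor. Consequently, the complementary locus is proper over an affine
variety of dimension at most the rank of $G$, and the turning locus on an arbitrary
normal crossings compactification is the indeterminacy locus of one fixed rational map.
For general $G$ we prove semiampleness relative to a finite quotient of an abelian variety.
As applications, we determine the varieties on which every flat connection is regular, and
those on which every flat connection is trivial. The proof uses the twistor family of a wild
harmonic bundle to split Stokes structures along curves in the boundary.
\end{abstract}

\section*{Introduction}

Near a pole, the solutions of a linear differential equation in one variable grow like
exponentials of finitely many polar parts, the \emph{irregular values}. On an algebraic curve,
any nonempty finite set of points can be the set of irregular singularities, and its complement
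is affine. In higher dimension, irregular values exist only away from certain
\emph{turning points}. Kedlaya \cite{ked1, ked2} and Mochizuki \cite{moc} proved that turning
points can be removed by blowing up, and this settles the local theory. Two global questions
remain. Which divisors can be the irregular locus of a connection? And is there a geometric
object, intrinsic to the connection, which governs all resolutions of its turning points?

Once turning points are removed, the irregularity is a nef divisor. In general it has no better
positivity: a connection of rank $1$ on a surface of Serre has an irregularity divisor no multiple
of which moves (Example~\ref{E:Serre}). The purpose of this paper is to show that connections of
rank $1$ are the only source of this behavior.

Let $\calE$ be a flat bundle on a smooth quasi-projective variety $X$, and suppose for the moment
that its differential Galois group $G$ is semisimple. We construct a canonical dominant morphism
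$f: X \to Y$ to a normal \emph{affine} variety of dimension at most $\rank G$, and a canonical
projective compactification $\Yb$ of $Y$, with the following properties
(Theorem~\ref{T:compactification}).
\begin{itemize}
\item The pullback of $\calE$ along a morphism $Z \to X$ is regular if and only if $f$ is constant
on $Z$.
\item On every normal crossings compactification of $Z$, the turning locus is the indeterminacy
locus of the rational map to $\Yb$.
\item The irregularity of $\calE$ is the pullback of a nef and big divisor on $\Yb$ with support
$\Yb \setminus Y$.
\end{itemize}
Thus $\Yb$ plays for an irregular connection the role which the Baily-Borel compactification plays
for a variation of Hodge structure. In particular, an irregular connection with semisimple Galois
group can exist only if $X$ has nonconstant regular functions.

The paper has three parts, which we now describe. We then compare the results with earlier work.

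\subsection{Polar parts and divisors}

In the first part (\S~\ref{sec:polar}--\ref{sec:irregular}), we attach to $\calE$ a divisor
$\St(\calE)$, the \emph{Stokes divisor}. It has the same support as the irregularity, and it records
the pole orders of differences within triples of irregular values. The variety $\Yb$ will be the
ample model of $\St(\calE)$. On a generically finite cover, the irregular values become global
polar parts, and each has an obstruction in $H^1(\calO)$ to being the polar part of a function.
These obstructions are usually nonzero. We show that for semiampleness, it is enough that they
vanish on the curves on which $\St(\calE)$ has degree $0$.

\subsection{Splitting along boundary curves}

The second part (\S~\ref{sec:stokes}--\ref{sec:orthogonal}) is the core of the paper. We prove that
for an irreducible connection, all irregular values have the same obstruction on such a curve $F$
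(Theorem~\ref{T:obstruction}). The curve $F$ may be rigid, and the connection $\calE$ by itself
gives no local reason for the equality. We therefore place $\calE$ in its twistor family, which
depends on a parameter $\lambda$. An obstruction $o$ twists the corresponding formal summand along
$F$ by the line bundle $\exp(o/\lambda)$, which has an essential singularity at $\lambda = 0$. It
follows that for very general $\lambda$, no Stokes multiplier can link two summands with different
obstructions. The resulting splitting extends to all $\lambda \in \PP^1$, so it is independent of
$\lambda$ and orthogonal for the harmonic metric. Since the metric is real analytic, a splitting
near one point of the boundary then spreads over all of $X$.

\subsection{Global results}

In the third part (\S~\ref{sec:global}), we prove semiampleness (Theorem~\ref{T:semiample}) and
construct $\Yb$. There is no restriction on $G$, provided that one works relative to a finite
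quotient of an abelian variety determined by objects of rank $1$.

Several consequences follow. A global form of the Turrittin decomposition holds on $X$ exactly when
$X$ has no nonconstant regular functions (Theorem~\ref{T:Turrittin}). All flat bundles on $X$ are
regular exactly when all closed $1$-forms on finite \'etale covers of $X$ are logarithmic
(Corollary~\ref{C:regular}). All flat bundles on $X$ are trivial exactly when $X$ has neither
nontrivial connected finite \'etale covers nor nonconstant regular functions
(Corollary~\ref{C:trivial}); this extends the theorem of Malcev and Grothendieck
\cite{malcev, groth} to irregular connections. Finally, Shafarevich morphisms exist for all flat
bundles (Corollary~\ref{C:Shafarevich}).

\subsection{Further remarks}

The closest earlier result that we know is due to Loray, Pereira, and Touzet \cite{lpt}. They show
that an irregular connection with Galois group $\mathrm{SL}_2$ comes projectively from a curve, by
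proving that its irregular locus is supported on fibres of a fibration. There the irregularity has
square zero, and the Hodge index theorem and Ueda theory apply. In higher rank the irregularity can
have any numerical dimension, and one must also contract curves which do not move. Kedlaya
\cite{ked3} studied the irregularity as a b-divisor, and its positivity relative to a fixed smooth
model; our concern is absolute positivity, and we do not use that paper. The bound by the rank of
$G$ has a counterpart in Zuo's theorem on nonrigid representations \cite{zuo}. The corresponding
semiampleness theorem for variations of Hodge structure is due to Bakker, Filipazzi, Mauri, and
Tsimerman \cite{bfmt}.

Our analytic input is Mochizuki's theory of wild harmonic bundles. He has also used the spectral
cover of the Higgs field to control turning points \cite{moc2}. The principle that a splitting which
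is holomorphic on the whole twistor line must be orthogonal goes back to Simpson \cite{simpson}.

We do not prove that the irregularity divisor is itself semiample. We prove that it is abundant,
and that it supports a semiample divisor, when $G$ is semisimple.

\section{Preliminaries on polar parts}
\label{sec:polar}

We begin with a semiampleness criterion which does not involve connections.

\setcounter{theorem}{0}
\begin{notation}
All varieties are irreducible and defined over $\CC$, and $X$ is a smooth quasi-projective variety.
A \emph{compactification} of $X$ is a smooth projective variety $\Xb \supseteq X$ such that
$D = \Xb \setminus X$ is a simple normal crossings divisor. A \emph{morphism of compactifications}
$\Zb \to \Xb$ is required to carry $Z$ into $X$. A \emph{curve in $\Xb$} is a nonconstant morphism
$\nu: F \to \Xb$ from a smooth connected projective curve. Divisors may have rational coefficients.
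\end{notation}

\subsection{Obstruction classes}

\begin{defn}
A \emph{polar part} on $\Xb$ is a global section $\psi$ of $\calO_{\Xb}(*D)/\calO_{\Xb}$. By GAGA, we
may use either the algebraic or the analytic topology. The \emph{obstruction}
$\ob(\psi) \in H^1(\Xb, \calO)$ is the class of the cocycle formed by the differences of local lifts
of $\psi$.

A finite set $\Psi$ of polar parts is \emph{principal} if $1$ and the local lifts of the elements of
$\Psi$ generate an invertible fractional ideal. We write this ideal as $\calO(P(\Psi))$, where
$P(\Psi)$ is an effective divisor supported on $D$. These notions commute with pullback along
morphisms of compactifications.
\end{defn}

\begin{remark} \label{R:nef}
If $\Psi$ is principal and $P = P(\Psi)$, then $\Psi$ generates $\calO(P)/\calO = \calO(P)|_P$.
Hence $P$ is nef. If a curve $\nu$ is disjoint from $P$, then $\nu^* \ob(\psi) = 0$ for all
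$\psi \in \Psi$, because $0$ is a lift of $\psi$ away from $P$.
\end{remark}

\begin{lemma} \label{L:closed form}
For any polar part $\psi$, there is a closed algebraic $1$-form $\omega$ on $X$ whose local
primitives on $\Xb$ are lifts of $\psi$.
\end{lemma}
\begin{proof}
By Hodge theory, $H^1(\Xb, \CC) \to H^1(\Xb, \calO)$ is surjective. We may thus choose local analytic
lifts of $\psi$ whose differences are constant. Their differentials glue to a meromorphic form.
\end{proof}

\begin{example} \label{E:Serre}
Let $X$ be the nontrivial $\mathbb{G}_a$-torsor over an elliptic curve, and let $\Xb$ be the
associated $\PP^1$-bundle. Serre observed that $\calO(X) = \CC$ \cite[Chapter~VI, \S 3]{hartshorne}.
The local fibre coordinates define a polar part $\psi$ with $P(\{\psi\}) = D$. For $\omega$ as in
Lemma~\ref{L:closed form}, the connection $(\calO_X, d + \omega)$ has irregularity $D$. This divisor
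is nef and nonzero, but none of its multiples moves.
\end{example}

\subsection{A criterion for semiampleness}

\begin{defn} \label{D:abelian}
Suppose we are given a set of classes in $H^1(\Xb, \calO) = H^1(\Alb \Xb, \calO)$. Let $B$ be the
largest abelian subvariety of $\Alb \Xb$ on which they all vanish. We call $A = (\Alb \Xb)/B$ the
\emph{abelian variety of these classes}. The classes are pulled back from $A$. A morphism from a
smooth projective variety to $\Xb$ has constant composite with $\Xb \to A$ if and only if the classes
pull back to zero along it. Indeed, the image of its Albanese variety is an abelian subvariety whose
$H^1(\calO)$ injects into that of the given variety.
\end{defn}

\begin{prop} \label{P:criterion}
Let $\Psi_1, \dots, \Psi_N$ be principal sets of polar parts on $\Xb$. Let $p: \Xb \to S$ be a
morphism to a projective variety, let $H$ be an ample divisor on $S$, and put
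$L = \sum_i P(\Psi_i) + p^* H$. Suppose that for every curve $\nu$ with $\deg \nu^* L = 0$, we have
$\nu^* \ob(\psi) = 0$ for all $\psi \in \bigcup_i \Psi_i$. Then $L$ is semiample.
\end{prop}
\begin{proof}
Put $P_i = P(\Psi_i)$, and let $\alpha: \Xb \to A$ be the map to the abelian variety of the classes
$\ob(\psi)$. For each $i$, these classes define an extension
\[
0 \to \calO_A \to V_i \to \calO_A^{\Psi_i} \to 0.
\]
Its pullback to $\Xb$ is the extension obtained from
$0 \to \calO \to \calO(P_i) \to \calO(P_i)/\calO \to 0$ by pulling back along the surjection
$\calO^{\Psi_i} \to \calO(P_i)/\calO$. We thus have a surjection $\alpha^* V_i \to \calO(P_i)$ taking
the section $1$ to $1$.

Let $\mathbf{P}$ be the fibre product over $A$ of the projective bundles of quotients of the $V_i$.
Let $H_i \subset \mathbf{P}$ be the zero divisor of the section $1$ of the $i$-th tautological line
bundle. The restriction $\calO(H_i)|_{H_i}$ is a quotient of $\calO^{\Psi_i}$, so it is globally
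generated. We obtain a morphism $\gamma: \Xb \to \mathbf{P} \times S$ with $L = \gamma^* M$, where
$M = \sum_i H_i + H$. It suffices to prove that $M$ is ample on $W = \gamma(\Xb)$.

Any irreducible curve in $W$ is the image of a curve $\nu$ in $\Xb$. Suppose that
$\deg \nu^* L = 0$. As all summands of $L$ are nef, $\nu$ is contracted in $S$. By hypothesis it is
contracted in $A$. But $M$ is ample on the fibres of $\mathbf{P} \times S \to A \times S$, so
$\gamma \circ \nu$ is constant, a contradiction. Hence $M$ has positive degree on every curve in $W$.

Now let $T \subseteq W$ be a subvariety of positive dimension. Each $\calO(H_i)|_T$ has a nonzero
section, whether or not $T \subseteq H_i$, and so does a multiple of $H$. Thus a multiple of $M|_T$ is
linearly equivalent to an effective divisor, which is nonzero by the previous paragraph. By induction
on $\dim T$, we get $M^{\dim T} \cdot T > 0$. The Nakai-Moishezon criterion finishes the proof.
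\end{proof}

\section{Irregular values}
\label{sec:irregular}

We next define the divisors attached to a connection, and state the results of Kedlaya and Mochizuki
which we will use.

\subsection{The Stokes divisor}

\begin{defn}
A \emph{flat bundle} on $X$ is an algebraic vector bundle with an integrable connection, not assumed
regular. Its \emph{Galois group} $G$ is the Tannakian group of the category which it generates. We
use the following standard facts \cite{katz}. The Galois group of a pullback, to a variety or to a
punctured formal disc, is a subgroup of $G$. It has finite index for a pullback along a dominant
morphism. There is a finite \'etale Galois cover of $X$ with group $G/G^\circ$, on which the Galois
group becomes the identity component $G^\circ$.
\end{defn}

\begin{defn}
Let $\calE$ be a flat bundle of rank $r$ on $X$, and let $x \in D$. Following \cite{ked2}, we say
that $\calE$ has a \emph{good formal structure} at $x$ if the following holds after adjoining roots of
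local equations for the components of $D$. The formal completion of $\calE$ at $x$ is a direct sum of
twists of regular connections by connections $(\calO, d + d\phi)$. Moreover, list the \emph{irregular
values} $\phi$ with multiplicities as $\phi_1, \dots, \phi_r$, and put $\phi_0 = 0$; then each
difference $\phi_a - \phi_b$ either has no pole, or is a unit divided by a monomial. The other points
of $D$ form the \emph{turning locus}.

At the generic point of a component $D_j$ of $D$, irregular values always exist by Turrittin's
theorem. Let $m_j(a,b) \in \QQ_{\geq 0}$ be the order of the pole of $\phi_a - \phi_b$ along $D_j$.
We have the \emph{irregularity divisors}
\[
\Irr(\calE) = \sum_j \sum_{a=1}^r m_j(a,0) D_j, \qquad
\Irr(\End \calE) = \sum_j \sum_{a,b=1}^r m_j(a,b) D_j,
\]
and we define the \emph{Stokes divisor} by
\[
\St(\calE) = \sum_j \sum_{a,b,c=0}^r \max\{m_j(a,b), m_j(a,c)\} D_j.
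\]
These divisors depend only on the semisimplification of $\calE$. The flat bundle $\calE$ is
\emph{regular} if $\Irr(\calE) = 0$.
\end{defn}

\begin{remark} \label{R:divisors}
The triples $(a,0,0)$ contribute $\Irr(\calE)$ to $\St(\calE)$, and the triples $(a,b,b)$ with
$a, b \geq 1$ contribute $\Irr(\End \calE)$. Since $m_j(a,b) \leq \max\{m_j(a,0), m_j(b,0)\}$, we have
\[
\Irr(\calE) \leq \St(\calE) \leq (r+1)^3 \Irr(\calE).
\]

At a point with a good formal structure, the polar monomials of $\phi_a - \phi_b$ and
$\phi_a - \phi_c$ are comparable under divisibility. Otherwise $\phi_b - \phi_c$ would have a pole
without being a unit divided by a monomial. So the pair $\{\phi_a - \phi_b, \phi_a - \phi_c\}$ is
principal there. Good formal structures pull back along morphisms of compactifications, and it follows
that all three divisors commute with pullback away from the turning locus.
\end{remark}

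\begin{theorem}[Kedlaya, Mochizuki] \label{T:KM}
Let $\calE$ be a flat bundle on $X$.
\begin{enumerate}
\item[(a)] Every compactification of $X$ is dominated by one on which $\calE$ has no turning points.
\item[(b)] The turning locus is closed. An open subset $U$ of $\Xb$ misses it if and only if, for each
of $\calE$ and $\End \calE$, there is a divisor on $U$ whose pullback to any normal modification of $U$
computes the irregularity along every prime divisor.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), see \cite[Theorem~8.1.3]{ked2} and \cite[Chapter~16]{moc}; the version in \cite{moc} leaves
$X$ unchanged. For (b), see \cite[Propositions~5.1.4 and~5.2.3]{ked2}.
\end{proof}

\subsection{Wild harmonic bundles}

\begin{defn}
A \emph{harmonic bundle} on $X$ is a Higgs bundle $(V, \bar\del, \theta)$ with a hermitian metric $h$
such that the connections
\[
\nabla^\lambda = \bar\del + \del + \lambda^{-1} \theta + \lambda \theta^\dagger \qquad
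(\lambda \in \CC^\times)
\]
are flat. Here $\bar\del + \del$ is the Chern connection and $\dagger$ denotes the adjoint. The metric
is real analytic in flat frames, by elliptic regularity. The pullback of $V$ to $\CC \times X$ is a
holomorphic bundle for $\bar\del + \lambda \theta^\dagger + \bar\del_\lambda$, and carries the family
of $\lambda$-connections $\DD = \lambda \del + \theta$.

We use Mochizuki's notion of a \emph{good wild} harmonic bundle on $\Xb$ \cite[\S 1.2]{moc}. Near each
point of $D$, after a ramified cover, such a Higgs bundle is a direct sum of pieces on which the
eigenvalues of $\theta - d\phi$ are multivalued logarithmic forms. The meromorphic functions $\phi$,
taken modulo holomorphic functions, are the \emph{irregular values of $\theta$}. They form a good set;
in particular, they and their differences either have no pole or are units divided by monomials. The
harmonic bundle is \emph{unramified} if no cover is needed. These conditions are stable under pullback
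along morphisms of compactifications.
\end{defn}

\begin{theorem}[Mochizuki] \label{T:metric}
Let $\calE$ be a semisimple flat bundle on $X$. After replacing $\Xb$ by a compactification dominating
it, there is a good wild harmonic bundle with $(V, \nabla^1) = \calE^{\mathrm{an}}$, such that the Gram
matrix of a local algebraic frame of $\calE$ and its inverse have polynomial growth along $D$. The
irregular values of $\calE$ are twice those of $\theta$. We may take the metric to be an orthogonal sum
over a given decomposition of $\calE$ into irreducible summands.
\end{theorem}
\begin{proof}
See \cite[\S 7.4 and Chapter~16]{moc}, or the summary in \cite[\S 1.3]{moc2}.
\end{proof}

\begin{theorem}[Mochizuki] \label{T:family}
Let $(V, \theta, h)$ be an unramified good wild harmonic bundle on $\Xb$. The holomorphic bundle on
$\CC \times X$ extends to a locally free $\calO_{\CC \times \Xb}(*(\CC \times D))$-module $\calQ$, on
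which $\DD$ is meromorphic, with the following properties.
\begin{enumerate}
\item[(a)] Each $\lambda_0 \in \CC$ has a neighborhood $U$ such that $\calQ$ has a locally free lattice
$\Lambda$ over $U \times \Xb$ of the following kind. Its completion at any point of $U \times D$ is a
direct sum $\bigoplus \Lambda_\phi$ over the irregular values of $\theta$, with $\DD - d\phi$
logarithmic on $\Lambda_\phi$. If we group together values whose differences have no pole along a given
component $D_1$ of $D$, then the decomposition is defined on the completion along $U \times D_1$.
\item[(b)] Let $\lambda \neq 0$, and restrict to a disc transverse to $D$ at a smooth point. On a small
sector, let $v_1, \dots, v_r$ be a $\nabla^\lambda$-horizontal basis which splits the Stokes filtration
of the fibre $\calQ^\lambda$, with $v_i$ belonging to the value $\phi_i$. Then the Gram matrix of the
sections $\exp((\lambda^{-1} + \bar\lambda) \phi_i) v_i$ and its inverse have polynomial growth.
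\end{enumerate}
\end{theorem}
\begin{proof}
For (a), see \cite[\S 11.1]{moc}, and \cite[\S 2.4]{moc} for the last sentence. For (b), the extension
of $(V, \nabla^\lambda)$ defined by polynomial growth has irregular values
$(\lambda^{-1} + \bar\lambda) \phi$ \cite[\S 7.4]{moc}, and it has the same Stokes filtrations as
$\calQ^\lambda$ \cite[Theorem~11.1.2]{moc}.
\end{proof}

The Higgs field allows us to make the irregular values global.

\begin{defn} \label{D:split}
An unramified good wild harmonic bundle has \emph{global eigenvalues} if the eigenvalues of $\theta$ are
single-valued meromorphic $1$-forms $\omega_1, \dots, \omega_r$ on $\Xb$, and there are polar parts
$\phi_1, \dots, \phi_r$ on $\Xb$ such that each $\omega_a - d\phi_a$ is logarithmic. The germs of the
$\phi_a$ are then the irregular values of $\theta$ at every point. We put $\phi_0 = 0$ and
\[
P_{abc} = P(\{\phi_a - \phi_b, \phi_a - \phi_c\}),
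\]
which is defined by the argument of Remark~\ref{R:divisors}.
\end{defn}

\begin{lemma} \label{L:global}
Any good wild harmonic bundle on $\Xb$ becomes unramified with global eigenvalues after pullback along
a generically finite surjective morphism of compactifications.
\end{lemma}
\begin{proof}
The characteristic polynomial of $\theta$ has meromorphic, hence algebraic, coefficients. Pass to a
smooth model of its splitting field on which the preimage of $D$ has simple normal crossings. The
eigenvalues become meromorphic forms $\omega_a$. On a local ramified cover, $\omega_a - d\phi$ is
logarithmic for some irregular value $\phi$. A meromorphic function with logarithmic differential is
holomorphic, so $\omega_a$ determines $\phi$ modulo holomorphic functions. Therefore $\phi$ is invariant
under the group of the cover and descends by averaging. By uniqueness, the resulting germs glue to a
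polar part $\phi_a$. The local decomposition of the Higgs bundle is also invariant, and descends.
\end{proof}

\section{Stokes structures along a boundary curve}
\label{sec:stokes}

In this section, we show that distinct obstructions along a boundary curve force the Stokes structure
to split for most values of $\lambda$.

\setcounter{theorem}{0}
\begin{hypothesis} \label{H:curve}
Throughout \S~\ref{sec:stokes} and \S~\ref{subsec:twistor}, let $(V, \theta, h)$ be an unramified good
wild harmonic bundle with global eigenvalues. Let $D_1$ be a component of $D$, and let $y \in D_1$ be a
smooth point of $D$. Let $\nu: F \to \Xb$ be a curve which lies in $D_1$ and passes through $y$, such
that $\deg \nu^* P_{abc} = 0$ for all $a,b,c \geq 1$. Fix a class in $H^1(F, \calO)$, and let $I$ be the
set of indices $a \geq 1$ for which $\nu^* \ob(\phi_a)$ is equal to this class.
\end{hypothesis}

\subsection{The Stokes filtration}

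\begin{notation}
Choose a rational function $z$ on $\Xb$ which is a local equation for $D_1$ at $y$. Let
$F^\circ \subseteq F$ be the preimage of the set of smooth points of $D$ at which $z$ is a local equation
for $D_1$. If $\phi_a - \phi_b$ has a pole of order $m > 0$ along $D_1$, then the pullback $c_{ab}$ of
$z^m (\phi_a - \phi_b)$ is a unit on $F^\circ$. Finite covers of $F$ induce injections on $H^1(\calO)$,
so we may assume that each $c_{ab}$ has an $m$-th root in $\calO(F^\circ)^\times$.
\end{notation}

\begin{lemma} \label{L:constant}
Let $a, b, c \geq 1$.
\begin{enumerate}
\item[(a)] If $\phi_a - \phi_b$ has no pole along $D_1$, then $\phi_a = \phi_b$ near $\nu(F)$, and
$\nu^* \ob(\phi_a) = \nu^* \ob(\phi_b)$.
\item[(b)] If $\phi_a - \phi_b$ and $\phi_a - \phi_c$ have poles of the same positive order along $D_1$,
then $c_{ab}/c_{ac}$ is constant.
\end{enumerate}
\end{lemma}
\begin{proof}
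In (a), the divisor $P_{abb}$ misses $y$ and has degree $0$ on $F$, so it misses $\nu(F)$. Now apply
Remark~\ref{R:nef}. In (b), the curve lies in $P_{abc}$, and the two differences define nonzero sections
of $\nu^* \calO(P_{abc})$. This line bundle has degree $0$, so the sections are proportional.
\end{proof}

\begin{defn} \label{D:Stokes}
Let $\Phi$ be the set of germs at $y$ of $\phi_1, \dots, \phi_r$. By Lemma~\ref{L:constant}(a), we may
regard its elements as polar parts near $\nu(F)$. It is the disjoint union of
$\Phi' = \{\phi_a : a \in I\}$ and $\Phi'' = \{\phi_a : a \notin I\}$.

Put $T = F^\circ \times S^1$. We map $T$ to the real oriented blowup of $\Xb$ along $D$, sending
$(w, \vartheta)$ to the direction $\arg z = \vartheta$ at $\nu(w)$. Fix $\lambda \neq 0$. For
$t = (w, \vartheta)$ and $\phi_a \neq \phi_b$ in $\Phi$, write $\phi_a <_t \phi_b$ if
$\exp(-(\phi_a - \phi_b)/\lambda)$ decays in the direction $t$. This means that
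\[
\Real\bigl(c_{ab}(w) e^{-im\vartheta}/\lambda\bigr) > 0,
\]
where $m$ is the order of the pole. We call $t$ a \emph{Stokes direction} if one of these real parts
vanishes.

The horizontal sections of $\nabla^\lambda$ define a local system $\calL^\lambda$ on $T$. It carries the
\emph{Stokes filtration} of $\calQ^\lambda$, by subspaces $\calL^\lambda_{\leq \phi}$ of its stalks. We
recall its basic properties from \cite[Chapter~3]{moc} and \cite{sabbah}.
\begin{enumerate}
\item[(a)] Locally on $T$ the filtration is \emph{split}: there is a decomposition of $\calL^\lambda$ into
local systems $\calL_\phi$ such that $\calL^\lambda_{\leq \phi}$ has stalk
$\bigoplus_{\phi' \leq_t \phi} \calL_{\phi', t}$ at $t$. The graded pieces $\gr_\phi \calL^\lambda$ are
local systems on $T$.
\item[(b)] Multiplication by $\exp(\tilde\phi/\lambda)$, for a local lift $\tilde\phi$ of $\phi$, identifies
$\gr_\phi \calL^\lambda$ with the local system of the regular formal connection
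$(\Lambda_\phi[z^{-1}], \lambda^{-1}(\DD - d\tilde\phi))$.
\item[(c)] Let $\Delta$ be a small disc through $y$ transverse to $D_1$. An endomorphism of $\calL^\lambda$
over the circle at $y$ which preserves the filtration is a meromorphic horizontal endomorphism of
$\calQ^\lambda|_\Delta$. Its formal expansion is determined by its action on the graded pieces. If that
action is zero, the endomorphism is zero.
\end{enumerate}
\end{defn}

\subsection{Classes of local systems}

We need an invariant of local systems on $T$ which ignores the winding of Stokes directions.

\begin{defn}
Let $\calK$ be an irreducible local system on $F^\circ$. Its \emph{class} in $\Pic(F^\circ) \otimes \QQ$ is
the class of the algebraic line bundle underlying the regular connection with monodromy $\det \calK$,
divided by $\rank \calK$. For an arbitrary local system $\calK$ on $F^\circ$, let $\cl(\calK)$ be the set of
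classes of its irreducible constituents. If $\cl(\calK)$ and $\cl(\calK')$ are disjoint, every morphism
$\calK \to \calK'$ is zero. For a local system on $T$, we define $\cl$ by restriction to
$F^\circ \times \{0\}$.
\end{defn}

\begin{lemma} \label{L:graph}
Let $\calK$ be a local system on $T$. For any $g \in \calO(F^\circ)^\times$ and any constant $\tau$, the
restriction of $\calK$ to the graph $\vartheta = \tau + \arg g(w)$ has the same set of classes as $\calK$.
\end{lemma}
\begin{proof}
We may assume that $\calK$ is irreducible. It is then the external product of an irreducible local system
$\calK_0$ on $F^\circ$ and a local system of rank $1$ on $S^1$. Its restriction to the graph is the twist of
$\calK_0$ by the local system of $(\calO, d + \kappa\, dg/g)$ for some $\kappa \in \CC$. This connection is
regular and its line bundle is trivial.
\end{proof}

\begin{prop} \label{P:separate}
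There is a disc $U$ about $0$ such that for all nonzero $\lambda \in U$ outside a countable set, the sets
\[
\Sigma' = \bigcup_{\phi \in \Phi'} \cl(\gr_\phi \calL^\lambda), \qquad
\Sigma'' = \bigcup_{\phi \in \Phi''} \cl(\gr_\phi \calL^\lambda)
\]
are disjoint.
\end{prop}
\begin{proof}
Take $U$ and $\Lambda$ as in Theorem~\ref{T:family}(a), with $\lambda_0 = 0$. By
Lemma~\ref{L:constant}(a), the completion of $\Lambda$ along $U \times D_1$ decomposes near
$U \times \nu(F)$ as $\bigoplus_{\phi \in \Phi} \Lambda_\phi$. Let $\calV_\phi$ be the pullback of
$\Lambda_\phi$ to $U \times F$.

We first describe $\gr_\phi \calL^\lambda$ in terms of $\calV_\phi$. A logarithmic form $\eta$ on $\Xb$
defines a form $\eta - \Res_{D_1}(\eta)\, dz/z$ on $D_1$. Its pullback to $F$ has at most simple poles, all
outside $F^\circ$. Choose lifts $\phi^{(i)}$ of $\phi$ on open sets covering $\nu(F)$. Applying the
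operation just described to $\DD - d\phi^{(i)}$, we get local logarithmic $\lambda$-connections $\DD_i$ on
$\calV_\phi$, holomorphic in $\lambda \in U$. They satisfy $\DD_i - \DD_j = -dh_{ij}$, where
$h_{ij} = \nu^*(\phi^{(i)} - \phi^{(j)})$ is a cocycle for $\nu^* \ob(\phi)$. For $\lambda \neq 0$, let
\[
\calN_\phi(\lambda) = \exp(\nu^* \ob(\phi)/\lambda) \in \Pic^0(F)
\]
be the line bundle with transition functions $\exp(h_{ij}/\lambda)$. The operators $\lambda^{-1} \DD_i$ glue
to a logarithmic connection on $\calV_{\phi, \lambda} \otimes \calN_\phi(\lambda)$. By
Definition~\ref{D:Stokes}(b), its local system has the same constituents as $\gr_\phi \calL^\lambda$ on
$F^\circ \times \{0\}$. Indeed, for any logarithmic lattice, the $z$-adic filtration induces a canonical
finite filtration on the local system of the regular connection, whose associated graded object is the
local system of the restriction of the lattice to $z = 0$.

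Call a coherent subsheaf of $\calV_{\phi, \lambda}$ \emph{invariant} if it is preserved by the $\DD_i$. This
makes sense for all $\lambda \in U$, including $0$. For $\lambda \neq 0$, every constituent of
$\gr_\phi \calL^\lambda$ is the local system of $(\calW_2/\calW_1) \otimes \calN_\phi(\lambda)$ for some
invariant subsheaves $\calW_1 \subset \calW_2$. Define
\[
\mathcal{S}_\phi = \{(\lambda, \det \calW) : \calW \subseteq \calV_{\phi, \lambda} \text{ is invariant}\}
\subseteq U \times \Pic(F).
\]
After shrinking $U$ once, $\calV_\phi$ is a quotient of the pullback of a vector bundle on $F$. So the
subsheaves of its fibres are parametrized by countably many Quot spaces, each proper over $U$. Invariance is
a closed analytic condition, namely the vanishing of an $\calO$-linear map from $\calW$ to a twist of
$\calV_{\phi,\lambda}/\calW$. By the proper mapping theorem, $\mathcal{S}_\phi$ is a countable union of
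irreducible analytic sets which are proper over $U$.

The fibre of $\mathcal{S}_\phi$ over $\lambda \neq 0$ is countable. To see this, note that the subobjects of
a local system have only finitely many determinants. Hence $\det \calW$ takes finitely many values in
$\Pic(F^\circ)$, and $\Pic(F) \to \Pic(F^\circ)$ has countable kernel. It follows that each of our
irreducible analytic sets, unless it lies over $0$, is a point or a curve finite over $U$.

Now suppose that the proposition fails. Then there are $\phi \in \Phi'$ and $\phi' \in \Phi''$ such that
$\gr_\phi \calL^\lambda$ and $\gr_{\phi'} \calL^\lambda$ have constituents of the same class for uncountably
many $\lambda$. Put $o = \nu^* \ob(\phi - \phi')$, which is nonzero. Write these constituents using pairs of
invariant subsheaves $\calW_1 \subset \calW_2$ and $\calW_3 \subset \calW_4$, and clear denominators. We get
a relation in $\Pic(F)$, written additively:
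\begin{equation} \label{eq:relation}
\exp(no/\lambda) = \sum_{k=1}^4 n_k \det \calW_k + B.
\end{equation}
Here $n > 0$ and the $n_k$ are integers, and $B$ is a divisor supported on $F \setminus F^\circ$. By
countability, there is an uncountable set of $\lambda$ for which $n$, the $n_k$, and $B$ are fixed, and each
$(\lambda, \det \calW_k)$ lies on a fixed curve finite over $U$. The right side of \eqref{eq:relation} maps
the fibre product of these four curves onto an analytic set $C \subset U \times \Pic(F)$ which is finite
over $U$. The set of $\lambda \neq 0$ with $(\lambda, \exp(no/\lambda)) \in C$ is analytic and uncountable,
so it is all of $U \setminus \{0\}$.

Therefore $\exp(s o)$ has only finitely many cluster values as $s \to \infty$ in $\CC$. But $\Pic^0(F)$ is a
compact group, so $\exp(s_k o)$ tends to the identity along some sequence $s_k \to \infty$. Every point of
$\exp(\CC o)$ is thus a cluster value. As $o \neq 0$, there are infinitely many such points, a
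contradiction.
\end{proof}

\subsection{Splitting level by level}

\begin{prop} \label{P:split}
Suppose that $\Sigma' \cap \Sigma'' = \emptyset$ for a given $\lambda \neq 0$. Then $\calL^\lambda$ has an
idempotent endomorphism $\pi$ which preserves the Stokes filtration, and acts on $\gr_\phi \calL^\lambda$ by
$1$ for $\phi \in \Phi'$ and by $0$ for $\phi \in \Phi''$.
\end{prop}
\begin{proof}
We prove a more general statement by induction on $\#\Psi$. Let $\Psi \subseteq \Phi$, and let $\calL$ be a
local system on $T$ with a locally split filtration indexed by $\Psi$, whose graded pieces are the
$\gr_\phi \calL^\lambda$. We claim that $\calL$ has an idempotent $\pi$ as in the statement, with
$\cl(\operatorname{im} \pi) \subseteq \Sigma'$ and $\cl(\ker \pi) \subseteq \Sigma''$. If $\#\Psi = 1$, take
$\pi$ to be $1$ or $0$.

Otherwise, let $m$ be the largest pole order of a difference of elements of $\Psi$. Partition $\Psi$ into
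subsets $\Psi_1, \dots, \Psi_k$, where $k \geq 2$, by grouping elements whose difference has a pole of order
less than $m$. The order between elements of different subsets depends only on the subsets. So $\calL$ has a
coarser locally split filtration, by the sums $\calL_{\leq i} = \sum_{\phi \in \Psi_i} \calL_{\leq \phi}$. Its
graded pieces $\calL_i$ inherit filtrations indexed by $\Psi_i$. For $\phi \in \Psi_i$, the subspace
$\calL_{\leq \phi}$ is the preimage of $(\calL_i)_{\leq \phi}$ in $\calL_{\leq i}$. By induction, each
$\calL_i$ has an idempotent $\pi_i$ with the desired properties.

The leading coefficient of a difference of order $m$ depends only on the two subsets involved. By
Lemma~\ref{L:constant}(b), all of these coefficients are constant multiples of a single function $g^m$, with
$g \in \calO(F^\circ)^\times$. Use $(w, \tau)$ as coordinates on $T$, where $\tau = \vartheta - \arg g(w)$.
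The order on the subsets $\Psi_i$ then depends only on $\tau$, and the Stokes directions of each pair are
spaced $\pi/m$ apart. Divide the $\tau$-circle into $2m$ closed arcs of length $\pi/m$, whose endpoints are
not among these directions.

For a Stokes filtration of a single level $m$, there is a unique splitting over such an arc. It is obtained
by intersecting the filtrations at the two endpoints, which are opposite. This is classical; see
\cite{bjl} or \cite[\S 5]{malgrange}. For fixed $\tau$, the coarse filtration is locally constant in $w$,
and hence so is this splitting. Thus for each arc $J$, we get an isomorphism
$\calL \cong \bigoplus_i \calL_i$ over $F^\circ \times J$ which splits the coarse filtration and induces the
identity on its graded pieces. Let $\pi_J$ be the idempotent corresponding to $\bigoplus_i \pi_i$. By the
description of $\calL_{\leq \phi}$ above, $\pi_J$ preserves the full filtration. It has the required action
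on graded pieces.

Let $\tau_0$ be a common endpoint of two arcs $J$ and $J'$. By Lemma~\ref{L:graph}, on the graph
$\tau = \tau_0$ the images of $\pi_J$ and $\pi_{J'}$ have classes in $\Sigma'$, and their kernels have classes
in $\Sigma''$. There are no nonzero morphisms between local systems of these two kinds, so $\pi_J = \pi_{J'}$
on the graph. The $\pi_J$ therefore glue to an idempotent $\pi$ on $T$. Its image and kernel have the required
classes, again by Lemma~\ref{L:graph}.
\end{proof}

\section{Splitting of the harmonic bundle}
\label{sec:orthogonal}

We now pass from Stokes structures to the harmonic metric, first near $y$ and then on all of $X$.

\subsection{Continuation over the twistor line}
\label{subsec:twistor}

\begin{notation}
Retain Hypothesis~\ref{H:curve}. Let $X_0 \subseteq X$ be the Zariski open set on which
$\omega_a \neq \omega_b$ for all $a \in I$ and $b \notin I$. For such $a$ and $b$, the function
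$(\omega_a - \omega_b)(\del_z)$ has a pole of order at least $2$ along $D_1$, with leading coefficient
nonzero at $y$. So $X_0$ contains the intersection of $X$ with a neighborhood of $y$. On $X_0$, let $\Pi$ be
the projector onto the generalized eigenspaces of $\theta$ for the $\omega_a$ with $a \in I$. It is holomorphic
and commutes with $\theta$.

Let $\Delta$ be a small disc through $y$ transverse to $D_1$, with coordinate $z$, and put
$\Delta^* = \Delta \setminus \{y\}$. Let $\hat\pi$ be the formal projector onto
$\bigoplus_{\phi \in \Phi'} \Lambda_\phi$, on the completion of $\calQ|_{\CC \times \Delta}$ along $z = 0$. It
does not depend on the lattice, because the formal decomposition is unique for $\lambda \neq 0$.
\end{notation}

\begin{lemma} \label{L:converge}
The projector $\hat\pi$ is the expansion of an endomorphism $\pi(\lambda, z)$ of $V_z$ which is holomorphic in
$\lambda \in \CC$, is $\nabla^\lambda$-horizontal on $\Delta^*$ for $\lambda \neq 0$, and equals $\Pi$ for
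$\lambda = 0$.
\end{lemma}
\begin{proof}
Fix $\lambda_0 \neq 0$. Cover the circle of directions by finitely many small open arcs $J_k$, with no triple
intersections, whose endpoints are not Stokes directions for $\lambda_0$. By the Hukuhara-Turrittin theorem
with parameters \cite[Chapter~3]{moc}, the formal decomposition lifts to a horizontal decomposition on each
corresponding sector, holomorphically in $\lambda$ near $\lambda_0$. In particular $\hat\pi$ lifts to
horizontal endomorphisms $\pi_k$ on these sectors.

Let $C^0_\lambda$ and $C^1_\lambda$ be the spaces of \v{C}ech cochains for this cover, with values in the
sheaf of rapidly decaying horizontal endomorphisms. On an arc or an overlap, the sections of this sheaf form the
sum of the blocks of the lifted decomposition which decay in every direction of that arc. By our choice of
endpoints, the set of these blocks is constant for $\lambda$ near $\lambda_0$. So $C^0$ and $C^1$ are holomorphic
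vector bundles there. The coboundary $C^0 \to C^1$ is injective on each fibre, by
Definition~\ref{D:Stokes}(c), so its cokernel is also a vector bundle. The differences $\pi_k - \pi_{k+1}$ define
a holomorphic section of the cokernel. It vanishes at $\lambda$ if and only if the $\pi_k$ can be corrected so as
to glue, that is, if and only if $\hat\pi(\lambda)$ converges. If it vanishes identically, the correction is
holomorphic in $\lambda$.

Thus the set of $\lambda \in \CC^\times$ for which $\hat\pi(\lambda)$ converges is analytic. It is uncountable by
Propositions~\ref{P:separate} and~\ref{P:split} and Definition~\ref{D:Stokes}(c), so it is all of $\CC^\times$.
The sum $\pi$ is horizontal, so it is defined and holomorphic on all of $\CC^\times \times \Delta^*$.

In a frame of a lattice near $\lambda = 0$, write $\hat\pi = \sum_{n \geq 0} \hat\pi_n(\lambda) z^n$, with
$\hat\pi_n$ holomorphic at $0$. For small $\epsilon$ and $\rho$, the matrix $\pi$ is bounded on the torus
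$|\lambda| = \epsilon$, $|z| = \rho$. By Cauchy's estimate, $\rho^n \hat\pi_n(\lambda)$ is bounded uniformly in
$n$ for $|\lambda| = \epsilon$. By the maximum principle, the same bound holds for $|\lambda| \leq \epsilon$. So
$\pi$ extends holomorphically across $\lambda = 0$, after shrinking $\Delta$.

The idempotent $\pi(0,z)$ commutes with $\theta(\del_z)$. The eigenvalues of $\theta(\del_z)$ have the form
$\del_z \phi + O(z^{-1})$, with $\phi \in \Phi'$ on its image and $\phi \in \Phi''$ on its kernel. Hence it
equals $\Pi$.
\end{proof}

\begin{lemma} \label{L:adjoint}
For $\lambda \neq 0$, we have $\pi(\lambda, z)^\dagger = \pi(-1/\bar\lambda, z)$.
\end{lemma}
\begin{proof}
Put $\mu = -1/\bar\lambda$ and $\kappa = \lambda^{-1} + \bar\lambda$, so that $\mu^{-1} + \bar\mu = -\kappa$. The
formula for $\nabla^\lambda$ shows that $h$ pairs $\nabla^\lambda$-horizontal sections with $\nabla^\mu$-horizontal
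sections to give constants. Hence $\pi(\lambda)^\dagger$ is $\nabla^\mu$-horizontal.

On a small sector, choose a basis $v_i$ as in Theorem~\ref{T:family}(b). Since $\pi(\lambda)$ is an idempotent
preserving the filtration, we may take $v_i$ in its image if $\phi_i \in \Phi'$, and in its kernel otherwise. The
$h$-dual basis $v_i^*$ is $\nabla^\mu$-horizontal. By Theorem~\ref{T:family}(b), the norm of $v_i^*$ agrees up to
powers of $|z|$ with
\[
|\exp(\kappa \phi_i)| = |\exp(-(\mu^{-1} + \bar\mu) \phi_i)|.
\]
By the same theorem for $\mu$, it follows that $v_i^* \in \calL^\mu_{\leq \phi_i}$ in all directions of the sector
which are not Stokes directions. Counting dimensions, the $v_i^*$ split the filtration of $\calL^\mu$ in those
directions.

The operator $\pi(\lambda)^\dagger$ fixes $v_i^*$ if $\phi_i \in \Phi'$, and kills it otherwise. Therefore
$\pi(\lambda)^\dagger - \pi(\mu)$ strictly lowers the filtration of $\calL^\mu$ outside the Stokes directions. It
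does so in the Stokes directions as well, because the order of a pair reverses at each of its Stokes directions. By
Definition~\ref{D:Stokes}(c), it is zero.
\end{proof}

\begin{prop} \label{P:hermitian}
We have $\Pi = \Pi^\dagger$ on $\Delta^*$.
\end{prop}
\begin{proof}
Fix $z \in \Delta^*$. The function $\lambda \mapsto \pi(\lambda, z) \in \End(V_z)$ is entire by
Lemma~\ref{L:converge}. By Lemma~\ref{L:adjoint}, it tends to $\pi(0,z)^\dagger$ as $\lambda \to \infty$. By
Liouville's theorem it is constant.
\end{proof}

\subsection{Equality of obstructions}

We can now prove the main technical result of the paper.

\begin{theorem} \label{T:obstruction}
Let $\calE$ be an irreducible flat bundle on $X$, equipped with a harmonic bundle as in Theorem~\ref{T:metric}
which is unramified with global eigenvalues. Let $\nu: F \to \Xb$ be a curve such that $\deg \nu^* P_{abc} = 0$ for
all $a,b,c \geq 1$. Then
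\[
\nu^* \ob(\phi_1) = \cdots = \nu^* \ob(\phi_r).
\]
\end{theorem}
\begin{proof}
If $\nu(F) \not\subseteq D$, then $\nu(F)$ misses every $P_{abb}$, and Remark~\ref{R:nef} applies. So suppose that
$\nu(F) \subseteq D$. We may assume that $F$ is the normalization of $\nu(F)$. Let $I$ be the set of $a$ with
$\nu^* \ob(\phi_a) = \nu^* \ob(\phi_1)$.

Blow up $\nu(F)$ and resolve singularities, and pull all of our data back to the resulting compactification of $X$.
Its boundary has a component $D_1$ which maps onto $F$. Every point $y$ of $D_1$ lies on a curve $F' \to D_1$ which
dominates $F$. The divisors $P_{abc}$ have degree $0$ on $F'$, and $H^1(F, \calO) \to H^1(F', \calO)$ is injective.
Hence Hypothesis~\ref{H:curve} holds at every $y \in D_1$ which is a smooth point of the boundary, always with the
same set $I$, and thus with the same projector $\Pi$.

Choose a polydisc around one such point whose intersection with $X$ lies in $X_0$, and fibre it by discs transverse to
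$D_1$. By Proposition~\ref{P:hermitian}, the identity $\Pi = \Pi^\dagger$ holds near the center of each disc. Both
sides are real analytic on $X_0$. So the identity holds on each punctured disc, hence on an open set, and hence on
the connected set $X_0$.

Taking adjoints in $\bar\del \Pi = 0$ and $[\theta, \Pi] = 0$, we get $\del \Pi = 0$ and $[\theta^\dagger, \Pi] = 0$.
Thus $\Pi$ is $\nabla^1$-horizontal. It extends to $X$ because $\pi_1(X_0) \to \pi_1(X)$ is surjective. As an
orthogonal projector, it has norm at most $1$. By Theorem~\ref{T:metric}, its matrix in an algebraic frame of $\calE$
has polynomial growth, so $\Pi$ is an algebraic endomorphism of the flat bundle $\calE$. Since $\calE$ is irreducible
and $1 \in I$, we have $\Pi = 1$. That is, $I$ contains every index.
\end{proof}

\section{Semiampleness and its consequences}
\label{sec:global}

We conclude by combining Proposition~\ref{P:criterion} with Theorem~\ref{T:obstruction}.

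\setcounter{theorem}{0}
\begin{hypothesis} \label{H:global}
Throughout \S~\ref{subsec:semiample}--\ref{subsec:canonical}, let $\calE$ be any flat bundle of rank $r$ on $X$, with
Galois group $G$. Let $X_1 \to X$ be the finite \'etale cover with group $\Gamma = G/G^\circ$, and let
$\calE_1, \dots, \calE_s$ be the Jordan-H\"older constituents of $\calE$ on $X_1$.
\end{hypothesis}

\subsection{Semiampleness}
\label{subsec:semiample}

We first isolate the contribution of objects of rank $1$.

\begin{defn} \label{D:S}
Choose a compactification $\Xb_1$ of $X_1$. A closed meromorphic $1$-form with poles on a normal crossings divisor is
locally the sum of a logarithmic form and the differential of a meromorphic function. So the connection forms of
$\det \calE_i$ define a polar part $\zeta_i$ on $\Xb_1$. Let $A$ be the abelian variety of the classes $\ob(\zeta_i)$;
it does not depend on $\Xb_1$. The group $\Gamma$ permutes the isomorphism classes of the $\calE_i$, so it acts on the
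variety $A$ compatibly with $X_1 \to A$. Put $S = A/\Gamma$, let $p: X \to S$ be the induced morphism, and choose an
ample divisor $H$ on $S$.

If $G^\circ$ has no nontrivial characters, for instance if $G$ is semisimple, then each $\det \calE_i$ is trivial and
$S$ is a point. The same conclusion about $S$ holds for any $G$ if $H^1(\Xb_1, \calO) = 0$.
\end{defn}

\begin{lemma} \label{L:extend}
Let $g: Z \to X$ be a morphism from a smooth quasi-projective variety. Then $p \circ g$ extends to every
compactification $\Zb$ of $Z$. It is constant if $g^* \calE$ is regular.
\end{lemma}
\begin{proof}
Let $Z_1$ be a component of $Z \times_X X_1$. By Abhyankar's lemma, the normalization of $\Zb$ in $Z_1$ is locally a
quotient of a polydisc by a finite group. A meromorphic map from a manifold to an abelian variety is holomorphic, so
$Z_1 \to A$ extends to this normalization. The induced map to $S$ descends to $\Zb$. If $g^* \calE$ is regular, then
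the $\zeta_i$ pull back to zero on a compactification of $Z_1$ mapping to $\Xb_1$. So $Z_1 \to A$ is constant by
Definition~\ref{D:abelian}.
\end{proof}

\begin{theorem} \label{T:semiample}
Let $\Xb$ be a compactification on which $\calE$ has no turning points. Then
\[
L = \St(\calE) + p^* H
\]
is semiample. The divisors $L + \Irr(\calE)$ and $L + \Irr(\End \calE)$ are also semiample, and have degree $0$ on the
same curves as $L$. In particular, if $G^\circ$ has no nontrivial characters, then $\St(\calE)$ is semiample.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{T:metric} to $\bigoplus_i \calE_i$, and then apply Lemma~\ref{L:global}. We obtain a generically
finite surjection of compactifications $\Xb' \to \Xb$, factoring through a compactification of $X_1$, on which the
harmonic bundle is unramified with global eigenvalues. The pullbacks of the $\calE_i$ to $X'$ remain irreducible,
because their Galois groups are connected and so do not shrink. A divisor on a normal projective variety is semiample
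if its pullback along a surjective morphism of projective varieties is \cite[1.20]{fujita}. So we may work on $\Xb'$.

By Remark~\ref{R:divisors}, the pullback of $\St(\calE)$ is $\sum_{a,b,c=0}^r P_{abc}$, and the pullbacks of
$\Irr(\calE)$ and $\Irr(\End \calE)$ are partial sums of this sum. All terms are nef. Hence the three divisors in the
statement have degree $0$ on the same curves, and each has the form considered in Proposition~\ref{P:criterion}.

Let $\nu$ be one of these curves. Every $P_{abc}$ has degree $0$ on it. It is contracted in $S$, hence in $A$, so
$\nu^* \ob(\zeta_i) = 0$ for each $i$. Let $I_i$ be the set of indices $a$ belonging to the summand $\calE_i$. By
Theorem~\ref{T:obstruction}, the class $\nu^* \ob(\phi_a)$ is the same for all $a \in I_i$. On the other hand,
$\sum_{a \in I_i} 2\phi_a = \zeta_i$. Therefore $\nu^* \ob(\phi_a) = 0$ for all $a$, and
Proposition~\ref{P:criterion} applies.
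\end{proof}

\subsection{The canonical compactification}
\label{subsec:canonical}

\begin{defn}
For $\Xb$ as in Theorem~\ref{T:semiample}, let $f: \Xb \to \Yb$ be the morphism with connected fibres onto a normal
projective variety defined by the multiples of $L$. It contracts exactly the curves on which $L$ has degree $0$, so it
does not depend on $H$. By Remark~\ref{R:divisors}, the variety $\Yb$ and the restriction of $f$ to $X$ do not depend
on $\Xb$.
\end{defn}

\begin{theorem} \label{T:compactification}
Let $\Xb$ be a compactification without turning points, let $g: Z \to X$ be a morphism from a smooth quasi-projective
variety, and let $\Zb$ be any compactification of $Z$.
\begin{enumerate}
\item[(a)] The divisors $\St(\calE)$, $\Irr(\calE)$, and $\Irr(\End \calE)$ on $\Xb$ are pullbacks of effective nef
$\QQ$-Cartier divisors on $\Yb$.
\item[(b)] The flat bundle $g^* \calE$ is regular if and only if $f \circ g$ is constant.
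\item[(c)] The turning locus of $g^* \calE$ on $\Zb$ is the indeterminacy locus of $f \circ g: \Zb \dashrightarrow \Yb$.
\item[(d)] Suppose that $S$ is a point, as is the case when $G$ is semisimple. Then $\Irr(\calE)$ descends to a big
divisor on $\Yb$, and the complement $Y$ of the support of this divisor is affine. The variety
$\Xb \setminus \Supp \Irr(\calE)$ is proper over $Y$, and its ring of regular functions is the finitely generated ring
$\calO(Y)$. Moreover, $\dim Y \leq \rank G$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) A semiample divisor which has degree $0$ on all curves contracted by $f$ is $\QQ$-linearly equivalent to a pullback
from $\Yb$. This applies to $p^* H$ and to the three divisors of Theorem~\ref{T:semiample}. Taking differences, it holds
for $\St(\calE)$, $\Irr(\calE)$, and $\Irr(\End \calE)$. Since $f_* \calO = \calO$, these effective divisors are pullbacks
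of effective divisors. The latter are nef because their pullbacks are. In particular, $f(X)$ misses their supports.

For (b) and (c), choose a compactification $\Zb'$ of $Z$ which dominates $\Zb$ and maps to $\Xb$. By
Remark~\ref{R:divisors}, the three divisors of $g^* \calE$ on $\Zb'$ are pulled back from $\Yb$. The same holds on every
compactification dominating $\Zb'$.

(b) If $f \circ g$ is constant, its value lies in $f(X)$, so $\Irr(g^* \calE) = 0$. Conversely, suppose that $g^* \calE$ is
regular. Then $\St(g^* \calE) = 0$, and $p \circ g$ is constant by Lemma~\ref{L:extend}. So the ample class on $\Yb$ which
corresponds to $L$ is trivial on $\Zb'$, and $f \circ g$ is constant.

(c) Let $U \subseteq \Zb$ be an open set on which $f \circ g$ is defined. The pullbacks to $U$ of the divisors in (a) compute
the irregularities of $g^* \calE$ and $\End(g^* \calE)$ on every modification of $U$. By Theorem~\ref{T:KM}(b), there are no
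turning points in $U$. Conversely, let $U$ be the complement of the turning locus. By Remark~\ref{R:divisors} and
Lemma~\ref{L:extend}, over $U$ the pullback of $L$ to $\Zb'$ is the pullback of a divisor on $U$. So the fibres of
$\Zb' \to \Zb$ over $U$, which are connected, are contracted in $\Yb$. As $U$ is normal, $f \circ g$ is defined on $U$.

(d) Now $\St(\calE)$ descends to an effective ample divisor. By Remark~\ref{R:divisors}, $\Irr(\calE)$ descends to a big
divisor with the same support. So $Y$ is affine, and $\Xb \setminus \Supp \Irr(\calE) = f^{-1}(Y)$. This proves everything
except the bound on the dimension.

Work on $\Xb'$ as in the proof of Theorem~\ref{T:semiample}, and put $\rho = \rank G$. The polar divisors of the $\phi_a$ are
locally totally ordered, so $R = P(\{\phi_1, \dots, \phi_r\})$ is defined and nef. Let $D_j$ be a component of $R$. Restrict
$\calE$ to a formal disc transverse to $D_j$ at a very general point. The Galois group of this restriction is a subgroup of
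$G$. It contains a torus whose character group is the $\ZZ$-span of the restrictions of the $\phi_a$ \cite[\S 3.2]{vdps}. So
this span has rank at most $\rho$. There are only countably many integral combinations of the $\phi_a$, so one which vanishes
on our disc defines the zero section of $\calO(R)|_{D_j}$. The images of the $\phi_a$ generate this line bundle, which is
therefore generated by at most $\rho$ sections. Hence $R^\rho \cdot D_j = 0$ for each $j$, and $R^{\rho+1} = 0$.

Finally, $\St(\calE)$ is nef and is at most $(r+1)^3 R$. Intersecting with powers of an ample class, we find that
$\St(\calE)^{\rho+1}$ has degree $0$. As $\St(\calE)$ is the pullback of an ample divisor on $\Yb$, this gives
$\dim \Yb \leq \rho$.
\end{proof}

\begin{remark} \label{R:Airy}
In case (d), $\Irr(\calE)$ is the pullback of a nef and big divisor, so its Iitaka dimension equals its numerical dimension.
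Example~\ref{E:Serre} shows that some hypothesis is needed for this. The bound on $\dim Y$ is sharp. The Airy connection on
$\mathbb{A}^1$ has Galois group $\mathrm{SL}_2$, and both it and its endomorphism bundle are irregular at infinity. The sum of
its pullbacks along the $d$ coordinates of $\mathbb{A}^d$ has Galois group $\mathrm{SL}_2^d$. This sum is irregular on every
curve, so $\dim Y = d$.
\end{remark}

\subsection{Applications}

We first obtain a global form of the Turrittin decomposition.

\begin{theorem} \label{T:Turrittin}
The following conditions are equivalent.
\begin{enumerate}
\item[(a)] Every regular function on $X$ is constant.
\item[(b)] Every semisimple flat bundle on $X$ becomes isomorphic, on a finite \'etale cover, to a direct sum
$\bigoplus_i (\calO, d + \omega_i) \otimes \calR_i$, where the $\omega_i$ are closed algebraic $1$-forms and the $\calR_i$ are
regular flat bundles.
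\end{enumerate}
\end{theorem}
\begin{proof}
Assume (a), and let $\calE$ be semisimple. With notation as in Hypothesis~\ref{H:global}, the pullback of $\calE$ to $X_1$ is
$\bigoplus_i \calE_i$. We have $\calO(X_1) = \CC$, since this domain is integral over $\calO(X)$. The Galois group of $\calE_i$
is connected and acts irreducibly, so that of $\End \calE_i$ is semisimple. By Theorem~\ref{T:compactification}(d), the variety
$Y$ attached to $\End \calE_i$ is affine and dominated by $X_1$, so it is a point. By Theorem~\ref{T:compactification}(b),
$\End \calE_i$ is regular. Hence along each boundary component, all irregular values of $\calE_i$ are equal to
$\zeta_i/\rank \calE_i$. Apply Lemma~\ref{L:closed form} to this polar part to get $\omega_i$. The twist of $\calE_i$ by
$(\calO, d - \omega_i)$ is regular, which proves (b).

Conversely, let $u$ be a nonconstant regular function. On every connected finite \'etale cover of $X$, the pullback of the Airy
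connection along $u$ has Galois group $\mathrm{SL}_2$, so it is irreducible. Its endomorphism bundle is irregular along the poles
of $u$. Thus (b) fails.
\end{proof}

The next statement identifies the varieties on which the Riemann-Hilbert correspondence needs no regularity hypothesis.

\begin{cor} \label{C:regular}
Every flat bundle on $X$ is regular if and only if, on every connected finite \'etale cover of $X$, every closed algebraic $1$-form
has at most logarithmic poles along the boundary of a compactification.
\end{cor}
\begin{proof}
If a closed form $\omega$ on a cover is not logarithmic, the direct image of $(\calO, d + \omega)$ on $X$ is irregular. Conversely,
suppose that all closed forms on covers are logarithmic. A function with logarithmic differential has no poles, so
$\calO(X) = \CC$. By Theorem~\ref{T:Turrittin}, every semisimple flat bundle becomes regular on a finite \'etale cover, and so is
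regular. Extensions of regular flat bundles are regular.
\end{proof}

\begin{cor} \label{C:trivial}
Every flat bundle on $X$ is trivial if and only if the \'etale fundamental group of $X$ is trivial and $\calO(X) = \CC$.
\end{cor}
\begin{proof}
A nontrivial connected finite \'etale cover gives a nontrivial flat bundle by direct image, and a nonconstant function $u$ gives
the nontrivial flat bundle $(\calO, d + du)$. Conversely, assume both conditions. Then $H^1(X, \CC) = 0$. By the algebraic de Rham
theorem, every closed algebraic $1$-form is the differential of a regular function, and so is zero. By Corollary~\ref{C:regular},
every flat bundle is regular. Its monodromy group is a finitely generated linear group with no nontrivial finite quotient, so is
trivial by Malcev's theorem \cite{malcev}.
\end{proof}

Finally, Bakker, Brunebarbe, and Tsimerman \cite[Theorem~1.3]{bbt} have shown the following. For any complex local system on $X$,
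there is a morphism $\mathrm{sh}$ from $X$ to an algebraic space such that the pullback of the local system along $g: Z \to X$ has
finite monodromy if and only if $\mathrm{sh} \circ g$ is constant. (We pass to the coarse space of their stack.) This extends to
irregular connections.

\begin{cor} \label{C:Shafarevich}
For every flat bundle $\calE$ on $X$, there is a morphism $\sigma$ from $X$ to an algebraic space with the following property. For any
morphism $g: Z \to X$ from a smooth quasi-projective variety, $g^* \calE$ has finite Galois group if and only if $\sigma \circ g$ is
constant.
\end{cor}
\begin{proof}
A flat bundle has finite Galois group if and only if it is regular and has finite monodromy. By Theorem~\ref{T:compactification}(b),
we may take $\sigma = (f, \mathrm{sh})$, where $\mathrm{sh}$ is attached to the local system of $\calE$.
\end{proof}

\end{document}
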